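\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cd}{\operatorname{cd}}

\title{$L^2$ harmonic forms and a uniform spectral gap for free Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that every discrete free group of isometries of $\HH^n$, $n\geq 4$, has critical exponent less than $n-1-\frac{1}{2500}$, and that the spectrum of its quotient starts at or above $\frac{n}{2500}$. Bowen obtained a gap depending on $n$ when $n$ is even, which left the odd dimensions open, and there is no gap for $n=2,3$. We first use the monotonicity formula of the stress-energy tensor to locate the $L^2$ harmonic forms of a totally geodesic subspace $\HH^{2m}\subset \HH^n$. Secondly, we prove a vanishing theorem for square-summable cycles of this subspace which stay near an orbit of the group. A comparison of the two results gives a linear isoperimetric inequality for the quotient. Finally, we estimate the limit sets of Schottky groups, and of other Kleinian groups of small cohomological dimension.
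\end{abstract}

\section{Introduction}

Kleinian groups supply many of the known examples of locally conformally flat (LCF) manifolds. A discrete group $\Gamma$ of isometries of the hyperbolic space $\HH^n$ acts conformally on $S^{n-1}$, and if it is torsion-free, the quotient of its domain of discontinuity is LCF. The size of $\Gamma$ is measured by its critical exponent $\delta(\Gamma)\in[0,n-1]$. This number determines the bottom $\lambda_0$ of the spectrum of $\Gamma\backslash\HH^n$, and for convex cocompact groups it is the Hausdorff dimension of the limit set \cite{S1,S2}. Positive scalar curvature of the conformal quotient forces $\delta(\Gamma)$ to be small (see \cite{SY,Na}). A basic question is whether the algebraic structure of $\Gamma$ alone can keep $\delta(\Gamma)$ away from $n-1$. Its first case is the following: \emph{is $\sup\delta(\Gamma)<n-1$, where $\Gamma$ runs over all discrete free groups of isometries of $\HH^n$?}

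For classical Schottky groups, whose fundamental domains are bounded by disjoint hyperplanes, such a gap was found by Phillips and Sarnak \cite{PS} for $n\geq4$ and by Doyle \cite{Doy} for $n=3$. For general free groups the answer is negative when $n=2,3$. In \cite{Bow}, Bowen gave a positive answer for every even $n\geq 4$, with a constant which depends on $n$ and comes from a Benjamini--Schramm limit. His method rests on the non-vanishing of an $L^2$-Betti number of the ambient space. An odd-dimensional hyperbolic space has no $L^2$ harmonic forms at all, and to our knowledge the question has remained open for every odd $n\geq5$. In this paper we answer it in all dimensions $n\geq 4$, with an explicit gap which does not depend on $n$:
\begin{equation}
h(\Gamma\backslash\HH^n)\geq\frac{\sqrt n}{25},\qquad
\lambda_0(\Gamma\backslash\HH^n)\geq\frac{n}{2500},\qquad
\delta(\Gamma)<n-1-\frac1{2500}. \label{main}
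\end{equation}
Here $h$ is the Cheeger constant. The group need not be finitely generated or geometrically finite.

In the first part, we study harmonic forms by means of the stress-energy tensor. Dong and Wei \cite{DW} and Dong, Lin and Wei \cite{DLW} derived monotonicity formulas and vanishing theorems from its conservation law. In \cite{DLW}, Sobolev and Poincar\'e inequalities on LCF manifolds are also used to exclude $L^2$ harmonic forms. We pass in the opposite direction, from harmonic forms to a Poincar\'e inequality. On $\HH^{2m}$, the conservation law paired with a conformal vector field removes every degree except $m$, in which the stress-energy tensor is trace-free. This recovers a theorem of Dodziuk \cite{D2}, and it gives the exact dimensions of the spaces of cycles and boundaries that we shall need.

On the other hand, the harmonic forms do not have to live on $\HH^n$ itself. We consider all totally geodesic immersions of $\HH^{2m}$ into $\Gamma\backslash\HH^n$ at once, with their invariant measure. If $\Gamma$ is free and $m\geq2$, we show that a square-summable $m$-cycle of $\HH^{2m}$ has no harmonic part as soon as its support is mapped into a bounded set $U$. If $U$ had a small boundary, a dimension count would produce cycles over $U$ with non-zero harmonic part. This proves the isoperimetric inequality in (\ref{main}), and the parity of $n$ plays no role. The idea that an $L^2$-Betti number obstructs small boundaries is Bowen's, and in degree one it appears in \cite{LPV}. The dimension count uses the trace on equivariant fields of operators as in Gaboriau \cite{Ga}. Restriction to a subgroup as a source of spectral gaps goes back to Burger and Sarnak \cite{BS}.

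Finally, we apply the inequality to limit sets. The estimates (\ref{main}) hold for all discrete groups of cohomological dimension at most two whose second $L^2$-Betti number is zero. A gap independent of $n$ holds for groups of cohomological dimension at most $d$ as soon as $n\geq\max\{4,2d+2\}$.

\section{Preliminaries}

Let $G$ be the isometry group of $\HH^n$, let $\Gamma\subset G$ be discrete and torsion-free, and set $N=\Gamma\backslash\HH^n$. The Cheeger constant and the bottom of the spectrum of $N$ are
\begin{equation*}
h(N)=\inf\frac{\int_N|\nabla u|\,dv}{\int_N|u|\,dv},\qquad
\lambda_0(N)=\inf\frac{\int_N|\nabla u|^2dv}{\int_Nu^2dv},
\end{equation*}
where $u$ runs over the non-zero elements of $C_0^\infty(N)$. Applying the first definition to $u^2$ gives Cheeger's inequality
\begin{equation}
\lambda_0(N)\geq \tfrac14h(N)^2. \label{cheeger}
\end{equation}
The critical exponent $\delta(\Gamma)$ is the infimum of the numbers $s>0$ for which $\sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma x)}$ converges. By the Elstrodt--Patterson--Sullivan formula \cite{S2},
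\begin{equation}
\lambda_0(N)=\delta(\Gamma)\big(n-1-\delta(\Gamma)\big)\quad\mbox{if}\quad\delta(\Gamma)>\frac{n-1}2. \label{EPS}
\end{equation}

We write $\cd\Gamma$ for the cohomological dimension over $\mathbb Z$, and $b_k^{(2)}(\Gamma)$ for the $L^2$-Betti numbers (see \cite{Lu}). For an integer $m\geq2$, consider the condition
\begin{equation*}
(C_m)\qquad\qquad \cd\Gamma\leq m\quad\mbox{and}\quad b_m^{(2)}(\Gamma)=0.
\end{equation*}
It implies that $\Gamma$ is torsion-free, and it holds whenever $\cd\Gamma<m$. In particular, all free groups satisfy $(C_2)$. So do infinite surface groups, and the fundamental groups of compact $3$-manifolds with non-empty boundary and hyperbolic interior \cite{LL}. We use the condition through the following standard fact (compare \cite{GN}).

\begin{lemma}\label{lem-resolution}
If $\Gamma$ satisfies $(C_m)$, then $\RR$ has a free resolution $P_*$ over $\RR\Gamma$ with $P_k=0$ for $k>m$, and the boundary map is injective on $\ell^2\Gamma\otimes_{\RR\Gamma}P_m$.
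\end{lemma}
\begin{proof}
The resolution exists by \cite[VIII.2]{Br}. If $\cd\Gamma<m$ we may take $P_m=0$. In general, a cycle in $\ell^2\Gamma\otimes_{\RR\Gamma}P_m$ involves finitely many basis elements, so it lies in the kernel of a map $(\ell^2\Gamma)^a\to(\ell^2\Gamma)^b$ given by a finite matrix over $\RR\Gamma$. Let $\mathcal N(\Gamma)$ be the group von Neumann algebra. Since $P_{m+1}=0$, the kernel of the same matrix on $\mathcal N(\Gamma)^a$ is a submodule of $H_m(\Gamma;\mathcal N(\Gamma))$, and therefore has dimension zero. The two kernels have the same dimension \cite[Theorem 6.24]{Lu}, and a Hilbert $\Gamma$-module of dimension zero is trivial.
\end{proof}

Let $Y$ be the set of all locally isometric covering maps $y:\HH^n\to N$. The group $G$ acts on $Y$ by $g\cdot y=y\circ g^{-1}$. As a $G$-space, $Y$ is $G/\Gamma$, which is the orthonormal frame bundle of $N$. It carries a $G$-invariant measure $\mu$. We normalize $\mu$ so that, for every $x\in\HH^n$, the map $y\mapsto y(x)$ sends $\mu$ to $dv$. For every unit tangent vector $\xi$ of $\HH^n$, the map $y\mapsto dy(\xi)$ then sends $\mu$ to the measure on the unit tangent bundle of $N$ which is given by $dv$ and the uniform probability measures on the fibres.

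For a relatively compact open set $U\subset N$ and $t>0$, put
\begin{equation*}
e_U(t)=\mu\{y\in Y:\ y(x)\in U,\ y(x')\notin U\},\qquad d(x,x')=t.
\end{equation*}
This does not depend on the choice of $x$ and $x'$, because $G$ is transitive on ordered pairs of points at distance $t$.

\begin{lemma}\label{lem-segment}
Let $u\in C_0^\infty(N)$ and $U_s=\{|u|>s\}$. Then for every $t>0$,
\begin{equation*}
\int_0^\infty e_{U_s}(t)\,ds\leq\frac{t}{2\sqrt n}\int_N|\nabla u|\,dv.
\end{equation*}
\end{lemma}
\begin{proof}
Let $c:[0,t]\to\HH^n$ be the unit speed geodesic from $x$ to $x'$. The left side is the integral over $Y$ of the positive part of $|u(y(x))|-|u(y(x'))|$. This difference has integral zero, so the left side is at most
\begin{equation*}
\frac12\int_Y\big|u(y(x))-u(y(x'))\big|\,d\mu
\leq\frac12\int_0^t\int_Y\big|du\big(dy(c'(s))\big)\big|\,d\mu\,ds.
\end{equation*}
The mean of $|du(\xi)|^2$ over a unit tangent sphere is $|\nabla u|^2/n$. By the Cauchy--Schwarz inequality, the inner integral is at most $n^{-1/2}\int_N|\nabla u|\,dv$.
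\end{proof}

\section{Monotonicity formula and $L^2$ harmonic forms on $\HH^{2m}$}

The stress-energy tensor of a $p$-form $\omega$ on a Riemannian manifold is
\begin{equation*}
S_\omega(\xi,\eta)=\tfrac12|\omega|^2\langle\xi,\eta\rangle-\langle i_\xi\omega,i_\eta\omega\rangle,
\end{equation*}
where the norms are such that $\sum_j|i_{e_j}\omega|^2=p|\omega|^2$ for an orthonormal basis $\{e_j\}$. If $\omega$ is closed and coclosed, it satisfies the conservation law $\operatorname{div}S_\omega=0$. Hence, for a vector field $\xi$ and a smooth bounded domain $B$ with outward normal $\nu$, we have (cf. \cite{DW,DLW})
\begin{equation}
\int_B\langle S_\omega,\nabla\xi\rangle\,dv=\int_{\partial B}S_\omega(\xi,\nu)\,ds. \label{conservation}
\end{equation}
Let $r$ be the distance from a point of $\HH^{2m}$, and let $B_\rho=\{r<\rho\}$.

\begin{proposition}\label{pro-monot}
Let $\omega$ be a closed and coclosed $p$-form on $\HH^{2m}$ with $p<m$. Then
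\begin{equation*}
\frac{1}{(\sinh\rho)^{2m-2p}}\int_{B_\rho}\cosh r\,|\omega|^2dv
\end{equation*}
is a non-decreasing function of $\rho>0$.
\end{proposition}
\begin{proof}
Take $\xi=\nabla\cosh r$. This field is conformal, with $\nabla\xi=\cosh r\cdot\mathrm{Id}$. The trace of $S_\omega$ is $(m-p)|\omega|^2$, and $S_\omega(\xi,\nu)\leq\frac12\sinh\rho\,|\omega|^2$ on $\partial B_\rho$. Writing $E(\rho)=\int_{B_\rho}\cosh r\,|\omega|^2dv$, we get from (\ref{conservation}) that
\begin{equation*}
(m-p)E(\rho)\leq\frac12\sinh\rho\int_{\partial B_\rho}|\omega|^2ds=\frac12\tanh\rho\;E'(\rho).
\end{equation*}
Thus $E'\geq(2m-2p)\coth\rho\,E$, which is the assertion.
\end{proof}

\begin{corollary}[Dodziuk \cite{D2}]\label{cor-vanishing}
Every $L^2$ harmonic $p$-form on $\HH^{2m}$ with $p\neq m$ is zero.
\end{corollary}
\begin{proof}
Such a form is closed and coclosed, and by the Hodge star we may assume $p<m$. Since $E(\rho)\leq\cosh\rho\,\|\omega\|_{L^2}^2$ and $2m-2p\geq2$, the non-decreasing quantity of Proposition \ref{pro-monot} tends to zero at infinity. Hence it vanishes identically.
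\end{proof}

We now transfer this result to cellular chains. Let $\Lambda$ be a torsion-free cocompact lattice of orientation preserving isometries of $\HH^{2m}$. Such lattices exist for every $m$ by \cite{Bo}. Let $X$ be a $\Lambda$-invariant decomposition of $\HH^{2m}$ into simplices or cubes, with finitely many orbits of cells. Denote by $X_k$ the set of $k$-cells, and by $D_k$ a set of representatives of its orbits. The action on $X_k$ is free, and we orient the cells invariantly.

Let $P_k$ be the orthogonal projection of $\ell^2(X_k)$ onto the closure $\mathcal B_k$ of $\partial\,\ell^2(X_{k+1})$. For $\sigma\in X_k$ set
\begin{equation*}
\theta(\sigma)=\langle P_k\sigma,\sigma\rangle\in[0,1].
\end{equation*}
We also put
\begin{equation*}
\alpha=\sum_{k=0}^{m-1}(-1)^{m-1-k}|D_k|,\qquad\beta=(-1)^m\chi(\Lambda\backslash\HH^{2m}).
\end{equation*}
By the Gauss--Bonnet theorem, $\beta=2\vol(\Lambda\backslash\HH^{2m})/\vol(S^{2m})>0$.

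\begin{proposition}\label{pro-dimensions}
With the above notation,
\begin{equation*}
\sum_{\tau\in D_{m-1}}\theta(\tau)=\alpha,\qquad
\sum_{\sigma\in D_m}\big(1-\theta(\sigma)\big)=\alpha+\beta.
\end{equation*}
\end{proposition}
\begin{proof}
The number $d_k=\sum_{\sigma\in D_k}\theta(\sigma)$ is the von Neumann dimension of $\mathcal B_k$. The Hodge decomposition of $\ell^2(X_k)$ gives
\begin{equation}
|D_k|=d_k+b_k^{(2)}(\Lambda)+d_{k-1},\qquad d_{-1}=0. \label{hodge}
\end{equation}
By the $L^2$ de Rham theorem \cite{D1}, $b_k^{(2)}(\Lambda)$ is the von Neumann dimension of the space of $L^2$ harmonic $k$-forms on $\HH^{2m}$. It is zero for $k\neq m$ by Corollary \ref{cor-vanishing}. The alternating sum of (\ref{hodge}) over all $k$ then gives $b_m^{(2)}(\Lambda)=\beta$. The alternating sum over $k<m$ gives $d_{m-1}=\alpha$. Finally, (\ref{hodge}) for $k=m$ reads $|D_m|-d_m=\alpha+\beta$.
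\end{proof}

\section{A vanishing theorem for cycles near an orbit}

From now on $n\geq2m$. We regard $\HH^{2m}$ as a totally geodesic subspace of $\HH^n$, and $\Lambda$ as a subgroup of $G$ by the inclusion $O(2m,1)\subset O(n,1)$. No relation between $\Lambda$ and $\Gamma$ is assumed. We write $V=X_0$ for the set of vertices.

Call a set $Z\subset\HH^n$ uniformly locally finite if, for every $R$, the number of its points in a ball of radius $R$ is bounded independently of the centre. The set $V$ and all orbits of discrete groups have this property. For such a set, let $C_k(Z)$ be the real vector space with basis $Z^{k+1}$, with the usual simplicial boundary. If $Z$ is not empty, $C_*(Z)$ is a resolution of $\RR$. Let $\widehat C_k(Z)$ be the space of square-summable chains on $Z^{k+1}$ which are supported on tuples of bounded diameter, the bound depending on the chain. For the cellular chain groups $C_k(X)$, the corresponding space is $\ell^2(X_k)$.

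A linear map between two of the spaces $C_k(Z)$, $C_k(X)$ will be called \emph{local} if it has the following property. For every $R$ there is an $L$ such that each basis element of diameter at most $R$ is sent to a chain of $\ell^1$-norm at most $L$, supported in the $L$-neighbourhood of that element. By uniform local finiteness, a given basis element of the target then occurs in the images of boundedly many basis elements of diameter at most $R$. So a local map is $\ell^2$-bounded on the span of these elements, and it extends to the corresponding spaces of square-summable chains. The extension enlarges supports by a bounded distance, and identities between local maps remain valid for their extensions. The following maps are local:

$(i)$ the boundary maps;

$(ii)$ the chain map $f_*$ induced by a map $f:Z\to Z'$ which moves points by a bounded distance, and the prism homotopy between two such chain maps;

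$(iii)$ a map which is equivariant under a group of isometries, provided that the basis elements of diameter at most $R$ of its source form finitely many orbits for every $R$.

\begin{theorem}\label{thm-cycles}
Let $\Gamma\subset G$ be a discrete group satisfying $(C_m)$. Let $z\in\ell^2(X_m)$ be a cycle whose support lies within bounded distance of an orbit of $\Gamma$. Then $z\in\partial\,\ell^2(X_{m+1})$.
\end{theorem}
\begin{proof}
Let $Z$ be the orbit. The complexes $C_*(X)$ and $C_*(V)$ are free resolutions of $\RR$ over $\RR\Lambda$. Hence there are $\Lambda$-equivariant chain maps $i:C_*(X)\to C_*(V)$ and $j:C_*(V)\to C_*(X)$, and an equivariant homotopy $K_1$, such that
\begin{equation}
ji-\mathrm{Id}=\partial K_1+K_1\partial. \label{homotopy1}
\end{equation}
All three maps are local by $(iii)$. Thus, for some $R$, the cycle $z_1=iz$ belongs to $\widehat C_m(V')$, where $V'=\{v\in V:\ d(v,Z)\leq R\}$. Choose a map $p:V'\to Z$ which moves points by at most $R$. Then $z_2=p_*z_1$ is a cycle in $\widehat C_m(Z)$, supported within bounded distance of $V$.

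Since $\Gamma$ is torsion-free, it acts simply transitively on $Z$. Therefore $C_*(Z)$ is a free resolution of $\RR$ over $\RR\Gamma$, and $\widehat C_*(Z)=\ell^2\Gamma\otimes_{\RR\Gamma}C_*(Z)$. Comparing it with the resolution of Lemma \ref{lem-resolution}, we obtain $\Gamma$-equivariant chain maps $\phi$ from $C_*(Z)$ to that resolution and $\psi$ in the opposite direction, and an equivariant homotopy $K_2$ on $C_*(Z)$, such that
\begin{equation*}
\mathrm{Id}-\psi\phi=\partial K_2+K_2\partial.
\end{equation*}
We tensor this identity with $\ell^2\Gamma$ and apply it to $z_2$. The chain $\phi z_2$ is a cycle of degree $m$, so it is zero by Lemma \ref{lem-resolution}. It follows that
\begin{equation}
z_2=\partial K_2z_2. \label{filling}
\end{equation}

The map $K_2$ is local by $(iii)$, so the filling in (\ref{filling}) stays near $V$. More precisely, there is an $R'\geq R$ such that $K_2z_2\in\widehat C_{m+1}(Z')$, where $Z'=\{x\in Z:\ d(x,V)\leq R'\}$. Note that $p(V')\subset Z'$. Choose a map $q:Z'\to V$ which moves points by at most $R'$. Let $K_3$ be the prism homotopy between $qp$ and the inclusion of $V'$ in $V$, so that $q_*p_*z_1-z_1=\partial K_3z_1$. Combining this with (\ref{filling}), we find
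\begin{equation*}
z_1=\partial c,\qquad c=q_*K_2z_2-K_3z_1\in\widehat C_{m+1}(V).
\end{equation*}
By (\ref{homotopy1}) we conclude that $z=jz_1-\partial K_1z=\partial(jc-K_1z)$, where $jc-K_1z\in\ell^2(X_{m+1})$.
\end{proof}

\begin{remark}
The constants in this proof depend on $\Gamma$ and on the distance from the orbit, and we have no control of them. Only the qualitative conclusion $z\in\mathcal B_m$ will be used. This is the reason why the estimates below are uniform.
\end{remark}

\section{Isoperimetric inequalities for Kleinian groups}

Let $\Gamma\subset G$ be a discrete group satisfying $(C_m)$, and let $U\subset N$ be open and relatively compact. For $y\in Y$, let $A_y$ be the subcomplex of $X$ formed by the cells all of whose vertices are mapped into $U$ by $y$. Then $A_{\lambda\cdot y}=\lambda A_y$ for $\lambda\in\Lambda$. For a cell $\sigma$ we set
\begin{equation*}
w(\sigma)=\mu\{y\in Y:\ \sigma\in A_y\}\leq\vol(U).
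\end{equation*}

\begin{proposition}\label{pro-trace}
For every relatively compact open set $U\subset N$,
\begin{equation}
(\alpha+\beta)\min_{\sigma\in D_m}w(\sigma)\leq\alpha\max_{\tau\in D_{m-1}}w(\tau). \label{key}
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal H=\ell^2(X_m)\oplus\ell^2(X_{m-1})$ and $D=D_m\cup D_{m-1}$. By a \emph{field} we mean a uniformly bounded family $T=(T_y)_{y\in Y}$ of operators on $\mathcal H$, with measurable matrix entries, such that $T_{\lambda\cdot y}=\lambda T_y\lambda^{-1}$ for all $\lambda\in\Lambda$. For a field of non-negative operators, define
\begin{equation*}
\Tr T=\sum_{\sigma\in D}\int_Y\langle T_y\sigma,\sigma\rangle\,d\mu(y)\in[0,\infty].
\end{equation*}
This functional is additive and monotone. Since $\Lambda$ preserves $\mu$, every field $T$ satisfies
\begin{align}
\nonumber\Tr(T^*T)&=\sum_{\sigma,\tau\in D}\sum_{\lambda\in\Lambda}\int_Y\langle T_y\sigma,\lambda\tau\rangle^2d\mu\\
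&=\sum_{\sigma,\tau\in D}\sum_{\lambda\in\Lambda}\int_Y\langle T_y\lambda^{-1}\sigma,\tau\rangle^2d\mu=\Tr(TT^*). \label{trace}
\end{align}

For $k=m-1,m$, let $\Pi_{k,y}$ be the orthogonal projection onto the closed span of the $k$-cells of $A_y$. Consider the field $T_y=\partial\,\Pi_{m,y}$. The partial isometry $W_y$ in its polar decomposition is the strong limit of $T_y(T_y^*T_y+\epsilon)^{-1/2}$ as $\epsilon\to0$, so $W$ is a field too. The field
\begin{equation*}
Q=\Pi_m-W^*W
\end{equation*}
consists of the orthogonal projections onto the spaces of square-summable $m$-cycles supported in $A_y$. By (\ref{trace}),
\begin{equation}
\sum_{\sigma\in D_m}w(\sigma)=\Tr\Pi_m=\Tr Q+\Tr(WW^*). \label{rank}
\end{equation}

We estimate the two terms on the right. The group of deck transformations of the covering $y$ is a conjugate of $\Gamma$ in $G$. As $U$ is relatively compact, $y^{-1}(U)$ lies within bounded distance of one of its orbits. Theorem \ref{thm-cycles}, applied to this conjugate, shows that the range of $Q_y$ is contained in $\mathcal B_m$. Therefore $Q\leq P_m$, and
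\begin{equation*}
Q=\Pi_mQ\,\Pi_m\leq\Pi_mP_m\Pi_m,\qquad\Tr Q\leq\sum_{\sigma\in D_m}\theta(\sigma)w(\sigma).
\end{equation*}
Next, $W_yW_y^*$ is the projection onto the closure of the range of $T_y$. This space is contained in $\mathcal B_{m-1}$, and also in the range of $\Pi_{m-1,y}$, because $A_y$ is a subcomplex. In the same way we obtain
\begin{equation*}
WW^*\leq\Pi_{m-1}P_{m-1}\Pi_{m-1},\qquad\Tr(WW^*)\leq\sum_{\tau\in D_{m-1}}\theta(\tau)w(\tau).
\end{equation*}
All these sums are finite. Substituting into (\ref{rank}) yields
\begin{equation*}
\sum_{\sigma\in D_m}\big(1-\theta(\sigma)\big)w(\sigma)\leq\sum_{\tau\in D_{m-1}}\theta(\tau)w(\tau).
\end{equation*}
Since $0\leq\theta\leq1$, the inequality (\ref{key}) follows from Proposition \ref{pro-dimensions}.
\end{proof}

Because $\beta>0$, the inequality (\ref{key}) prevents the numbers $w(\sigma)$ from all being close to $\vol(U)$. This gives the following result.

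\begin{theorem}\label{thm-general}
For every $m\geq2$ there is a constant $c_m\in(0,1]$, depending only on $m$, with the following property. If $n\geq2m$ and $\Gamma$ is a discrete group of isometries of $\HH^n$ satisfying $(C_m)$, then
\begin{equation*}
h(\Gamma\backslash\HH^n)\geq c_m\sqrt n,\qquad\lambda_0(\Gamma\backslash\HH^n)\geq\tfrac14c_m^2\,n.
\end{equation*}
\end{theorem}
\begin{proof}
Fix a lattice $\Lambda$ and an invariant triangulation $X$ of $\HH^{2m}$. These choices do not involve $n$ or $\Gamma$. For an edge $\tau$, let $t_\tau$ be the distance between its endpoints, and put $e=\sum_{\tau\in D_1}e_U(t_\tau)$. If $\sigma$ is a simplex with vertices $v_0,\dots,v_m$, then
\begin{equation*}
w(\sigma)\geq\vol(U)-\sum_{k=1}^me_U\big(d(v_0,v_k)\big)\geq\vol(U)-me.
\end{equation*}
Together with (\ref{key}) and $w(\tau)\leq\vol(U)$, this gives $\beta\vol(U)\leq m(\alpha+\beta)e$. We apply this to the sets $U_s=\{|u|>s\}$, where $u\in C_0^\infty(N)$, and integrate over $s>0$. By Lemma \ref{lem-segment},
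\begin{equation*}
\beta\int_N|u|\,dv\leq\frac{m(\alpha+\beta)}{2\sqrt n}\Big(\sum_{\tau\in D_1}t_\tau\Big)\int_N|\nabla u|\,dv.
\end{equation*}
This is the first inequality. The second one follows from (\ref{cheeger}).
\end{proof}

In the case $m=2$, a regular honeycomb leads to explicit constants.

\begin{theorem}\label{thm-explicit}
Let $n\geq4$, and let $\Gamma$ be a discrete group of isometries of $\HH^n$ which is free, or more generally satisfies $(C_2)$. Then
\begin{equation*}
h(\Gamma\backslash\HH^n)\geq\frac{\sqrt n}{25},\qquad\lambda_0(\Gamma\backslash\HH^n)\geq\frac n{2500}.
\end{equation*}
\end{theorem}
\begin{proof}
Let $X$ be the regular honeycomb $\{4,3,3,5\}$ of $\HH^4$ (see \cite{Co}). Its cells are compact cubes, and its vertex figure is the regular $600$-cell. Thus each vertex belongs to $120$ edges, $720$ squares, $1200$ three-dimensional cubes and $600$ four-dimensional cubes. Its symmetry group is a cocompact lattice. By Selberg's lemma, it has a torsion-free orientation preserving subgroup $\Lambda$ of finite index. Since a $k$-cube has $2^k$ vertices,
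\begin{equation*}
\big(|D_0|,\dots,|D_4|\big)=|D_0|\cdot\Big(1,\ 60,\ 180,\ 150,\ \frac{75}2\Big).
\end{equation*}
Consequently,
\begin{equation}
\alpha=59\,|D_0|,\qquad\beta=\frac{17}2|D_0|. \label{numbers}
\end{equation}
Adjacent vertices of the $600$-cell subtend the angle $\pi/5$ at its centre, so the squares of $X$ have angles $\pi/5$. Their side length $t$ is therefore given by $\cosh\frac t2=\cos\frac\pi4\big/\sin\frac\pi{10}$. Hence $\cosh t=5+2\sqrt5$, and $t<2.94$.

Write $v=\vol(U)$ and $e=e_U(t)$. Every edge $\tau$ has $w(\tau)=v-e$. Let $\sigma$ be a square. For $y\in Y$, let $a(y)$ and $b(y)$ be the numbers of vertices and of sides of $\sigma$ which belong to $A_y$. The possible values of $(a,b)$ are $(4,4)$, $(3,2)$, $(2,1)$, $(2,0)$, $(1,0)$ and $(0,0)$. The function $\frac34b-\frac12a$ equals $1$ in the first case, which is the case $\sigma\in A_y$, and it is non-positive in the others. Integrating over $Y$, we get
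\begin{equation*}
w(\sigma)\geq3(v-e)-2v=v-3e.
\end{equation*}
By (\ref{key}) and (\ref{numbers}), it follows that $135(v-3e)\leq118(v-e)$, that is,
\begin{equation*}
e_U(t)\geq\frac{17}{287}\vol(U).
\end{equation*}
Applying this to the sets $\{|u|>s\}$ and using Lemma \ref{lem-segment}, we conclude that
\begin{equation*}
h(N)\geq\frac{34}{287\,t}\sqrt n>\frac{34}{844}\sqrt n>\frac{\sqrt n}{25}.
\end{equation*}
The bound for $\lambda_0$ follows from (\ref{cheeger}).
\end{proof}

\begin{remark}\label{rem-sharp}
The assumption $n\geq4$ cannot be weakened. For $n=2$, a torsion-free non-cocompact lattice is free, and its quotient has finite area. For $n=3$, the figure-eight knot complement is a hyperbolic manifold of finite volume which fibres over the circle with fibre a punctured torus. Its infinite cyclic cover has a free fundamental group. In both cases $h=\lambda_0=0$ and $\delta(\Gamma)=n-1$. We do not claim that the numerical constants in Theorem \ref{thm-explicit} are optimal.
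\end{remark}

\section{Critical exponents and limit sets}

The inequalities of Sect.~5 give the gap announced in the introduction.

\begin{theorem}\label{thm-exponent}
Let $m\geq2$ and $n\geq2m$, and let $\Gamma$ be a discrete group of isometries of $\HH^n$ satisfying $(C_m)$. Then
\begin{equation*}
\delta(\Gamma)<n-1-\tfrac14c_m^2,
\end{equation*}
and one may take $c_2=\frac1{25}$. In particular, every discrete free group of isometries of $\HH^n$, $n\geq4$, satisfies
\begin{equation*}
\delta(\Gamma)<n-1-\frac1{2500}.
\end{equation*}
\end{theorem}
\begin{proof}
If $\delta(\Gamma)\leq\frac{n-1}2$, then $n-1-\delta(\Gamma)\geq\frac32$ and there is nothing to prove. Otherwise, (\ref{EPS}) and Theorems \ref{thm-general} and \ref{thm-explicit} give
\begin{equation*}
n-1-\delta(\Gamma)=\frac{\lambda_0(N)}{\delta(\Gamma)}\geq\frac{c_m^2\,n}{4(n-1)}>\frac{c_m^2}4.
\qedhere
\end{equation*}
\end{proof}

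Combining Theorem \ref{thm-exponent} with Remark \ref{rem-sharp}, we have
\begin{corollary}
Let $n\geq2$. The critical exponents of the discrete free groups of isometries of $\HH^n$ are bounded away from $n-1$ if and only if $n\geq4$.
\end{corollary}

The conformal group of $S^n$ is the isometry group of $\HH^{n+1}$. For a non-elementary convex cocompact group, the Hausdorff dimension of the limit set equals the critical exponent \cite{S1}. Hence we obtain the following statement, which involves no assumption on the scalar curvature.

\begin{corollary}
Let $M^n=\Omega/\Gamma$, $n\geq3$, be a closed LCF manifold, where $\Omega\subset S^n$ is the domain of discontinuity of a convex cocompact group $\Gamma$ satisfying $(C_2)$. Then
\begin{equation*}
\dim_{\mathcal H}(S^n\setminus\Omega)<n-\frac1{2500}.
\end{equation*}
This applies to every Schottky group acting on $S^n$, whether classical or not.
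\end{corollary}

Taking $m=\max\{2,d+1\}$ in Theorem \ref{thm-exponent} gives a bound in terms of the cohomological dimension alone.

\begin{corollary}\label{cor-cd}
For every $d\geq1$ there is an $\epsilon_d>0$ such that, for all $n\geq2d+2$, every discrete group $\Gamma$ of isometries of $\HH^n$ with $\cd\Gamma\leq d$ satisfies $\delta(\Gamma)<n-1-\epsilon_d$. In particular, if $n\geq4$ and $\delta(\Gamma)=n-1$, then $\cd\Gamma\geq[\frac n2]$.
\end{corollary}

\begin{remark}
In $\cite{Ka}$, Kapovich proved that the virtual homological dimension of a Kleinian group, taken relative to its cusp subgroups of rank at least two, is at most $\delta(\Gamma)+1$. Thus a small critical exponent forces a small dimension. Corollary \ref{cor-cd} is a statement in the other direction: a critical exponent close to $n-1$ forces a large dimension.
\end{remark}

\end{document}
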